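\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\Add}{\textsc{Add}}
\newcommand{\rank}{\operatorname{rank}}

\title{Linear Algebra over Finite Fields and Maximum Matching\\ in Polynomial Time and Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The determinant of an $n\times n$ matrix over a finite field can be computed in polynomial time with $O(n)$ field elements of working memory. We show that less memory than a single vector occupies is enough. Over $\F_2$, and over every field of polynomial size and polylogarithmic characteristic, we give deterministic polynomial-time algorithms that use $O(n\log\log n/\log n)$ bits and compute the determinant, the characteristic polynomial, the rank, and a solution of a linear system. As a consequence, the size of a maximum matching in an arbitrary $n$-vertex graph can be computed within the same space by a zero-error randomized algorithm in expected polynomial time.
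\end{abstract}

\section{Introduction}

Computing determinants and solving linear systems are among the oldest algorithmic tasks, and many combinatorial problems, including matching, reduce to them. Suppose that an $n\times n$ matrix over a finite field is held in read-only memory. Gaussian elimination needs working space for $n^2$ field elements. Methods based on matrix-vector products, such as Wiedemann's~\cite{Wiedemann}, run in polynomial time with $O(n)$ elements. Parallel algorithms~\cite{Berkowitz,Chistov} can be simulated with polylogarithmic space, but the simulation takes quasipolynomial time.

It is natural to ask for polynomial time and $o(n)$ space together. Such an algorithm cannot store a row of the matrix, or the solution that it prints. Chakraborty, Datta, and Shandilya~\cite{CDS} recently posed the existence of a polynomial-time sublinear-space determinant algorithm as an open problem, even allowing the memory to be catalytic. For matching, Agarwala and Mertz~\cite{AM} noted that no polynomial-time sublinear-space algorithm was known, even for bipartite graphs and even with randomness.

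\subparagraph{Our results}
We answer the determinant question affirmatively for finite fields of small characteristic, without catalytic memory. Over a field with $n^{O(1)}$ elements and characteristic $p$, we compute the determinant, the characteristic polynomial, the rank, and a solution of a linear system deterministically in polynomial time with
\[
 O\Bigl(\frac{n}{\log n}\cdot\log(p\log n)\Bigr)
\]
bits (Theorem~\ref{thm:det}). This is $O(n\log\log n/\log n)$ over $\F_2$, and it is $o(n)$ whenever $p=n^{o(1)}$. Over the integers the method gives $O(n)$ bits, so that case remains open.

We then compute the size of a maximum matching in a general $n$-vertex graph with $O(n\log\log n/\log n)$ bits (Theorem~\ref{thm:matching}). This algorithm is randomized, never errs, and takes expected polynomial time. The exponents in our running times are large constants, and we have not tried to reduce them.

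Our recursion loosely resembles the algorithm of Kiyomi, Ono, Otachi, Schweitzer, and Tarui~\cite{KOOST} for longest increasing subsequences. It divides the input into layers, keeps one thin layer as a checkpoint, and recomputes everything else. To find the subsequence itself, it cuts at a thin layer near the middle and recurses on both sides.

We work with the walks that make up a power of a matrix. Such a walk may visit the layers in any order, and no layer needs to occur near its middle. We therefore fix $k$ thin layers and cut a walk at the two visits to the highest layer that enclose its midpoint. The outer parts have at most half the length. The middle part may be long, but it avoids that layer. Every recursive call thus halves the length or loses a layer, so the recursion depth is $O(k+\log n)$ rather than a product of two parameters. This lets us take $k=\log n$ and work with vectors of $n/\log n$ field elements. These elements have $\Theta(\log n)$ bits even for a matrix over $\F_2$. A second step shortens them to $O(\log\log n)$ bits while multiplying the depth by a constant.

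\subparagraph{Related work}
Barnes, Buss, Ruzzo, and Schieber~\cite{BBRS} decide directed reachability in polynomial time with $n/2^{\Omega(\sqrt{\log n})}$ bits, also by storing thin layers. Related bounds are known for longest common subsequences~\cite{KHO}, and the space bound of~\cite{KOOST} was recently improved in~\cite{MK}. These algorithms need to preserve only one optimal path. A determinant is a sum with cancellations, so no walk can be discarded.

The closest techniques come from catalytic computation. Chmel, Dudeja, Kouck\'y, Mertz, and Rajgopal~\cite{CDKMR} count short walks by running the register program of Ben-Or and Cleve~\cite{BC} on $k$ blocks of vertices. Their time grows by a factor $\Theta(k)$ whenever the length doubles, which for walks of length $n$ is polynomial only when $k$ is constant. The determinant algorithm of~\cite{CDS} uses near-linear catalytic space. Maximum matching is in catalytic logspace~\cite{AM,CDKMS}, where the catalytic tape has polynomial length. Bipartite matching is in NC~\cite{CGGRT}, and general matching is in quasi-NC~\cite{ST}. These results do not give polynomial time together with sublinear total space.

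Most of our tools are classical: Kleene's elimination~\cite{Kleene}, the Newton iteration for matrix inverses~\cite{Schulz}, the three-register program of~\cite{BC}, and interpolation over all nonzero elements of a field, as used for instance by Cook and Mertz~\cite{CM}. A recursion that either halves a precision or removes a level also appears in Parys's algorithm for parity games~\cite{Parys}. Our contribution is the shallow formula of Section~\ref{sec:words}, the change of field in Section~\ref{sec:bits}, and the resulting time-space bounds.

\section{Preliminaries}

The input is read-only, the output is write-only, and we count the bits of working memory. The letter $n\ge2$ denotes the order of the input matrix or the number of vertices of the input graph. Logarithms have base~2, and a \emph{word} has $O(\log n)$ bits.

An input matrix may also be supplied by a polynomial-time subroutine that returns a requested entry. The space of the subroutine is then added to that of the algorithm, and the total time stays polynomial. We nest such subroutines only to constant depth.

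A finite field is \emph{admissible} if it has $n^{O(1)}$ elements. The hidden constants in our bounds may depend on this exponent. A field of characteristic $p$ is represented as $\F_p[z]/(f)$ for an irreducible polynomial $f$. Arithmetic in an admissible field takes $O(\log n)$ bits and polynomial time. The same holds, by exhaustive search, for constructing an admissible extension of a given degree and an embedding into it. We write $K^*=K\setminus\{0\}$.

\begin{observation}\label{obs:coef}
Let $K$ be a finite field, and let $P(x)=\sum_j P_jx^j$ have degree at most $|K|-2$, where the $P_j$ are elements of $K$ or matrices over $K$. Then, for $0\le j\le|K|-2$,
\[
 P_j=-\sum_{\alpha\in K^*}\alpha^{-j}P(\alpha).
\]
\end{observation}
\begin{proof}
The sum $\sum_{\alpha\in K^*}\alpha^{i-j}$ is $-1$ if $|K|-1$ divides $i-j$, and is $0$ otherwise. For $0\le i,j\le|K|-2$, the first case means $i=j$.
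\end{proof}

A \emph{formula of dimension $m$} over a commutative ring is an ordered binary tree whose leaves are labeled with $m\times m$ matrices over the ring and whose other nodes are labeled with $+$ or $\times$. Each node has a matrix as its \emph{value}, defined in the obvious way. The value of the formula is that of its root. If a formula has depth $D$ and its leaves are polynomial matrices of degree at most $a$, then its value has degree at most $2^Da$.

Our formulas are too large to store. We name a node by its \emph{address}, the sequence of left and right steps leading to it from the root. A formula over an admissible field is \emph{explicit} if it has depth $O(\log n)$ and dimension at most $n$, and the following can be done with $O(\log n)$ bits, given access to the input matrix: from an address, determine whether the node is a sum, a product, or a leaf, and in the last case return any requested entry of its label.

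\section{Kleene's elimination}\label{sec:kleene}

All our algorithms rest on computing an entry of a power $A^t$ of a matrix $A\in F^{n\times n}$. We first recall a classical description of these powers.

Fix an integer $k$ and put $m=\lceil n/k\rceil$. Pad $A$ with zeros to order $km$, and split its indices into \emph{layers} $V_1,\dots,V_k$ of $m$ consecutive indices each. Let $A_{ij}$ be the block with rows in $V_i$ and columns in $V_j$. A \emph{walk} of length $t\ge1$ is a sequence of indices $v_0,\dots,v_t$. Its \emph{weight} is $x^t\prod_{a=1}^t A(v_{a-1},v_a)$, where $x$ is an indeterminate, and its \emph{inner} indices are $v_1,\dots,v_{t-1}$.

For $0\le h\le k$, let $W^h_{ij}$ be the $m\times m$ matrix of formal power series whose entry at $(u,v)\in V_i\times V_j$ is the total weight of the walks from $u$ to $v$ with all inner indices in $V_1\cup\dots\cup V_h$. In particular,
\begin{equation}\label{eq:ends}
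 W^0_{ij}=xA_{ij},\qquad W^k_{ij}=\sum_{t\ge1}x^t(A^t)_{ij}.
\end{equation}
Every $W^h_{ij}$ has constant term zero. Hence for $h\ge1$ we can define
\[
 S^h=(I-W^{h-1}_{hh})^{-1}=\sum_{a\ge0}(W^{h-1}_{hh})^a .
\]

\subsection{Correctness of the elimination}

\begin{proposition}[\cite{Kleene}]\label{prop:kleene}
For $1\le h\le k$ and all $i,j$, we have $W^h_{ij}=W^{h-1}_{ij}+W^{h-1}_{ih}\,S^h\,W^{h-1}_{hj}$.
\end{proposition}
\begin{proof}
The walks with no inner index in $V_h$ contribute $W^{h-1}_{ij}$. Cut any other walk at all of its inner visits to $V_h$. This gives one piece counted by $W^{h-1}_{ih}$, then zero or more pieces counted by $W^{h-1}_{hh}$, and then one piece counted by $W^{h-1}_{hj}$. The decomposition is a bijection, and weights multiply.
\end{proof}

For example, with two layers we get
\[
 S^2=\bigl(I-xA_{22}-x^2A_{21}(I-xA_{11})^{-1}A_{12}\bigr)^{-1},
\]
the inverse of a Schur complement. With $k$ layers, the inverses are nested $k$ deep.

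\subsection{Cost of the direct implementations}

Every matrix in Proposition~\ref{prop:kleene} acts on a single layer, which is what we want for small space. The obstacle is time. To obtain the coefficient of $x^t$, we could cut off each geometric series after $t+1$ terms. This gives a formula of size $(t+1)^{O(k)}$. Alternatively, repeated squaring of the $k\times k$ block matrix gives a formula of size $(2k)^{O(\log t)}$. For $t=n$, both bounds are polynomial only when $k$ is constant.

\section{An algorithm using $O(n/\log n)$ words}\label{sec:words}

The first implementation above is wasteful because it computes every piece of a walk to full precision, although at most one piece is longer than half the walk. We use two copies of a half-precision approximation of $S^h$ for the outer parts of the walk, and one full-precision copy of $W^{h-1}_{hh}$ for the middle. The correction terms of Newton's iteration make every walk count exactly once.

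For $d\ge0$, define matrices over $F[x]$ by
\begin{align}
 \tW^{0,d}_{ij}&=xA_{ij}, \qquad\qquad \tS^{h,0}=I, \label{eq:base}\\
 \tS^{h,d}&=\bigl(\tS^{h,d-1}+\tS^{h,d-1}\bigr)
   +\Bigl(\tS^{h,d-1}\times\bigl(\tW^{h-1,d}_{hh}+(-I)\bigr)\Bigr)\times\tS^{h,d-1}
   &&(h,d\ge1), \label{eq:S}\\
 \tW^{h,d}_{ij}&=\tW^{h-1,d}_{ij}+\bigl(\tW^{h-1,d}_{ih}\times\tS^{h,d}\bigr)\times\tW^{h-1,d}_{hj}
   &&(h\ge1). \label{eq:W}
\end{align}
For example, $\tS^{1,d}=\sum_{a<2^d}(xA_{11})^a$. In general these matrices also contain unwanted terms of high degree, which we do not remove.

\begin{lemma}\label{lem:approx}
Modulo $x^{2^d}$, we have $\tS^{h,d}\equiv S^h$ and $\tW^{h,d}_{ij}\equiv W^h_{ij}$.
\end{lemma}
\begin{proof}
We use induction on $h+d$, treating $\tS^{h,d}$ before $\tW^{h,d}_{ij}$. The matrices in \eqref{eq:base} are correct by \eqref{eq:ends} and because $S^h$ has constant term $I$.

Let $h,d\ge1$, and put $M=I-W^{h-1}_{hh}$ and $X=\tS^{h,d-1}$. By induction, $I-MX=M(S^h-X)$ is divisible by $x^{2^{d-1}}$. Also by induction, $\tW^{h-1,d}_{hh}-I\equiv-M$ modulo $x^{2^d}$, so \eqref{eq:S} gives $\tS^{h,d}\equiv2X-XMX$ modulo $x^{2^d}$. Since $S^hM=I$,
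\[
 S^h-(2X-XMX)=S^h(I-MX)^2\equiv0\pmod{x^{2^d}}.
\]
This proves the claim for $\tS^{h,d}$. The claim for $\tW^{h,d}_{ij}$ follows by comparing \eqref{eq:W} with Proposition~\ref{prop:kleene} factor by factor.
\end{proof}

Unfolding \eqref{eq:base}--\eqref{eq:W} yields formulas of dimension $m$ whose leaves are $xA_{ij}$, $I$, and $-I$.

\begin{lemma}\label{lem:depth}
The formula for $\tW^{h,d}_{ij}$ has depth at most $7(h+d)$. If $k,d=O(\log n)$, then substituting for $x$ an element of an admissible extension of $F$ gives an explicit formula.
\end{lemma}
\begin{proof}
We show by the same induction that the formula for $\tS^{h,d}$ also has depth at most $7(h+d)-3$. The formulas in \eqref{eq:base} have depth $0$. In \eqref{eq:S}, the copies of $\tS^{h,d-1}$ lie at depth at most $3$ and $\tW^{h-1,d}_{hh}$ lies at depth $4$. The total depth is therefore at most $7(h+d-1)+4=7(h+d)-3$. In \eqref{eq:W}, all subformulas lie at depth at most $3$, and each has depth at most $7(h+d)-3$.

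To identify a node, read its address from left to right. It suffices to maintain the symbol being expanded, its indices $h,d,i,j$, and a position in the right-hand side of \eqref{eq:S} or \eqref{eq:W}. This takes $O(\log n)$ bits, as does computing an entry of a leaf.
\end{proof}

Keeping one vector for each level of the formula would cost about $n$ field elements again. We avoid this with the program of Ben-Or and Cleve~\cite{BC}, applied to vectors. It uses three registers $R_1,R_2,R_3$, which are shared by all recursive calls. See Algorithm~\ref{alg:add}.

\begin{algorithm}
\caption{Adding $\sigma M_gR_b$ to $R_a$, where $M_g$ is the value of node $g$, $\sigma=\pm1$, and $a\ne b$}\label{alg:add}
\begin{algorithmic}[1]
\Procedure{Add}{$g,\sigma,a,b$}
 \If{$g$ is a leaf}
  \State $R_a(u):=R_a(u)+\sigma\sum_v M_g(u,v)R_b(v)$ for $u=1,\dots,m$
 \ElsIf{$g=g_1+g_2$}
  \State $\Add(g_1,\sigma,a,b)$; \ $\Add(g_2,\sigma,a,b)$
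 \Else \Comment{$g=g_1\times g_2$}
  \State let $c$ be the index in $\{1,2,3\}\setminus\{a,b\}$
  \State $\Add(g_2,1,c,b)$; \ $\Add(g_1,\sigma,a,c)$; \ $\Add(g_2,-1,c,b)$; \ $\Add(g_1,-\sigma,a,c)$
 \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:registers}
Any entry of the value of an explicit formula of dimension $m$ over a field $K$ can be computed in polynomial time with $O(m\log|K|+\log n)$ bits.
\end{lemma}
\begin{proof}
We claim that, whatever the registers contain, $\Add(g,\sigma,a,b)$ adds $\sigma M_gR_b$ to $R_a$ and leaves the other two registers as it found them. This is immediate for leaves and follows by induction for sums. For a product, the third call restores $R_c$, and the total added to $R_a$ is
\[
 \sigma M_{g_1}(R_c+M_{g_2}R_b)-\sigma M_{g_1}R_c=\sigma M_{g_1}M_{g_2}R_b .
\]
To obtain entry $(u,v)$, set $R_1$ to the $v$th unit vector and $R_2=R_3=0$. Call $\Add(\text{root},1,2,1)$ and read $R_2(u)$.

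If the depth is $D$, there are $O(4^D)=n^{O(1)}$ calls. Each level of the stack stores $O(1)$ bits, namely $\sigma$, $a$, $b$, the type of the node, and which of its calls is running. These data determine the current address. Apart from the registers, we thus need $O(\log n)$ bits.
\end{proof}

Combining the three lemmas gives our first algorithm.

\begin{theorem}\label{thm:words}
Let $F$ be admissible, $A\in F^{n\times n}$, and $1\le t\le n^{O(1)}$. Any entry of $A^t$ can be computed in polynomial time with $O(n/\log n)$ words.
\end{theorem}
\begin{proof}
Set $k=\lceil\log n\rceil$, let $d$ be the least integer with $2^d>t$, and put $D=7(k+d)=O(\log n)$. Suppose that the required entry lies in block $(i,j)$. By \eqref{eq:ends} and Lemma~\ref{lem:approx}, this block of $A^t$ is the coefficient of $x^t$ in $\tW^{k,d}_{ij}$. By Lemma~\ref{lem:depth}, that polynomial has degree at most $2^D$.

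Let $K$ be the smallest extension of $F$ with at least $2^D+2$ elements. It has at most $|F|(2^D+2)$ elements and hence is admissible. Observation~\ref{obs:coef} gives
\begin{equation}\label{eq:power}
 (A^t)_{ij}=-\sum_{\alpha\in K^*}\alpha^{-t}\,\tW^{k,d}_{ij}(\alpha).
\end{equation}
We compute the required entry of each term by Lemmas~\ref{lem:depth} and~\ref{lem:registers}, reusing the space. The dimension is $m=O(n/\log n)$, and an element of $K$ occupies one word.
\end{proof}

\section{An algorithm using $o(n)$ bits}\label{sec:bits}

Theorem~\ref{thm:words} still uses $\Theta(n)$ bits, because the interpolation in \eqref{eq:power} needs a field of polynomial size even when $F=\F_2$. This section removes most of that loss.

\begin{theorem}\label{thm:bits}
Let $F$ be an admissible field of characteristic $p$, let $A\in F^{n\times n}$, and let $1\le t\le n^{O(1)}$. Any entry of $A^t$ can be computed in polynomial time with $O(\frac{n}{\log n}\log(p\log n))$ bits.
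\end{theorem}

\subsection{High-level idea}

An element of $K$ is a polynomial over $\F_p$ of degree $O(\log n)$. We would like to keep only its value at one point of a much smaller field $E$. Evaluation respects sums and products, but products raise the degree, and eventually $E$ has too few points to determine the result. We therefore cut the formula into slices of height $\ell$ and reduce the degree after each slice. The reduction is a linear operation, so it can be written as a sum over the points of $E$. If $|E|=2^{O(\ell)}$, this sum adds only $O(\ell)$ levels to a slice that already has $\ell$ levels.

\subsection{A key lemma}

Write $K=\F_p[z]/(f)$, and let $r$ be the degree of $f$. Put $\ell=\lceil\log(pr)\rceil$, and let $E$ be the smallest extension of $\F_p$ with more than $2^\ell r$ elements. Then
\begin{equation}\label{eq:E}
 2^\ell(r-1)\le|E|-2
 \qquad\text{and}\qquad
 |E|\le p\,2^\ell r\le2^{2\ell}.
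\end{equation}
If $K$ is admissible, then $\ell=O(\log n)$ and $E$ is admissible. We do not require $E$ to be a subfield of $K$.

For a matrix $M$ over $K$, let $\widehat M(z)$ be its representative over $\F_p[z]$ of degree less than $r$. For $\omega\in E^*$, define $M[\omega]=\widehat M(\omega)$, a matrix over $E$. Let $\rho_j(z)$ be the remainder of $z^j$ modulo $f$. For $\omega,\xi\in E^*$, put
\[
 \lambda(\omega,\xi)=-\sum_{j=0}^{|E|-2}\xi^{-j}\rho_j(\omega)\in E .
\]

\begin{lemma}\label{lem:slice}
Let $\phi$ be a formula over $K$ with depth at most $\ell$ and value $M$. For $\xi\in E^*$, let $\phi[\xi]$ be the value of the formula over $E$ obtained by replacing each leaf label $L$ with $L[\xi]$. Then, for every $\omega\in E^*$,
\[
 M[\omega]=\sum_{\xi\in E^*}\lambda(\omega,\xi)\,\phi[\xi].
\]
\end{lemma}
\begin{proof}
Replace each leaf label $L$ with $\widehat L(z)$ and evaluate the formula over $\F_p[z]$, without any reduction. Call the result $P(z)=\sum_jP_jz^j$. Its degree is at most $2^\ell(r-1)\le|E|-2$.

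Reduction modulo $f$ is a ring homomorphism, so $\widehat M(z)=\sum_jP_j\rho_j(z)$. Evaluation at $\xi$ is also a ring homomorphism, so $P(\xi)=\phi[\xi]$. Applying Observation~\ref{obs:coef} over $E$, we obtain
\[
 M[\omega]=\sum_{j=0}^{|E|-2}P_j\,\rho_j(\omega)
 =-\sum_{j=0}^{|E|-2}\sum_{\xi\in E^*}\xi^{-j}\rho_j(\omega)P(\xi)
 =\sum_{\xi\in E^*}\lambda(\omega,\xi)\,\phi[\xi].\qedhere
\]
\end{proof}

\subsection{The algorithm}

We apply Lemma~\ref{lem:slice} to every slice of a formula.

\begin{lemma}\label{lem:descent}
Let $\Phi$ be an explicit formula over $K$ with value $M$. For every $\omega\in E^*$, there is an explicit formula $\Phi_\omega$ over $E$ with the same dimension and with value $M[\omega]$. The algorithm describing $\Phi_\omega$ takes $\omega$ as a parameter.
\end{lemma}
\begin{proof}
For a node $g$ of $\Phi$ with value $M_g$, we define a formula $\Psi(g,\omega)$. If $g$ is a leaf, then $\Psi(g,\omega)$ is a single leaf labeled $M_g[\omega]$.

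Otherwise, let $\phi_g$ be the subtree rooted at $g$, cut off at distance $\ell$ from $g$. Its leaves $g_1,\dots,g_b$ are the descendants of $g$ at distance $\ell$ and the leaves of $\Phi$ below $g$ at smaller distance. Define
\[
 \Psi(g,\omega)=\sum_{\xi\in E^*}\bigl(\lambda(\omega,\xi)I\bigr)\times
 \phi_g\bigl(\Psi(g_1,\xi),\dots,\Psi(g_b,\xi)\bigr),
\]
where the sum is arranged as a balanced binary tree and $\lambda(\omega,\xi)I$ is a leaf. By induction, $\Psi(g_i,\xi)$ has value $M_{g_i}[\xi]$. Lemma~\ref{lem:slice}, applied to $\phi_g$ with leaf labels $M_{g_i}$, shows that $\Psi(g,\omega)$ has value $M_g[\omega]$. We take $\Phi_\omega=\Psi(\text{root},\omega)$.

By \eqref{eq:E}, each expansion uses at most $2\ell$ levels for the sum, one for the scalar, and $\ell$ for $\phi_g$. If $\Phi$ has depth $D$, then $\Phi_\omega$ has depth at most $\lceil D/\ell\rceil(3\ell+1)=O(D+\ell)=O(\log n)$.

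To identify a node of $\Phi_\omega$, read its address from left to right. Maintain the address of the current node of $\Phi$, the two evaluation points of the current expansion, and the position within that expansion. The points of earlier expansions can be forgotten, so $O(\log n)$ bits suffice. The value $\lambda(\omega,\xi)$ is computed from its definition. An entry of $M_g[\omega]$ for a leaf $g$ is computed from the corresponding entry of $M_g$. Both take $O(\log n)$ bits.
\end{proof}

Since $\widehat M$ has degree at most $r-1\le|E|-2$, Observation~\ref{obs:coef} recovers $M$ from the matrices $M[\omega]$. Algorithm~\ref{alg:power} puts the steps together.

\begin{algorithm}
\caption{Computing entry $(u,v)$ of block $(i,j)$ of $A^t$}\label{alg:power}
\begin{algorithmic}[1]
\State choose $k,d,K$ as in Theorem~\ref{thm:words}, choose $E$ as in \eqref{eq:E}, and set $y:=0$
\For{$\alpha\in K^*$}
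 \State let $\Phi$ denote the formula for $\tW^{k,d}_{ij}(\alpha)$ \Comment{not stored}
 \For{$a=0$ \textbf{to} $r-1$}
  \State $c_a:=-\sum_{\omega\in E^*}\omega^{-a}\cdot\bigl(\text{entry $(u,v)$ of the value of $\Phi_\omega$}\bigr)$ \Comment{Lemma~\ref{lem:registers}}
 \EndFor
 \State $y:=y-\alpha^{-t}\sum_{a<r}c_az^a$ \Comment{each $c_a$ lies in $\F_p$; arithmetic in $K$}
\EndFor
\State \Return $y$
\end{algorithmic}
\end{algorithm}

\subsection{Time and space complexity}

\begin{proof}[Proof of Theorem~\ref{thm:bits}]
By Lemma~\ref{lem:descent} and Observation~\ref{obs:coef}, the element $\sum_ac_az^a$ of $K$ is entry $(u,v)$ of $\tW^{k,d}_{ij}(\alpha)$. Hence Algorithm~\ref{alg:power} evaluates \eqref{eq:power}.

It applies Lemma~\ref{lem:registers} at most $|K|\cdot r\cdot|E|=n^{O(1)}$ times, always to an explicit formula of dimension $m=O(n/\log n)$ over $E$. Since $r=O(\log n)$, we have $\log|E|\le2\ell=O(\log(p\log n))$. The registers therefore fit in the claimed space. All other data, including the coefficients $c_a$, occupy $O(\log n)$ bits.
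\end{proof}

\section{Algorithms for determinants and linear systems}

The usual reductions from linear algebra to matrix powers must be chosen with care here, since we can enlarge the matrix only by a constant factor. Chistov's identity~\cite{Chistov} and the following result have this property.

\begin{proposition}[Mulmuley~\cite{Mulmuley}]\label{prop:rank}
Let $B$ be a symmetric $N\times N$ matrix over a field, and let $Y=\operatorname{diag}(1,y,\dots,y^{N-1})$ for an indeterminate $y$. Then $\rank B$ is the degree in $x$ of $\det(I-xYB)$.
\end{proposition}

\begin{theorem}\label{thm:det}
Let $F$ be an admissible field of characteristic $p$, let $A\in F^{n\times n}$, and let $b\in F^n$. Each of the following can be done deterministically in polynomial time with $O(\frac{n}{\log n}\log(p\log n))$ bits:
\begin{enumerate}
 \item computing the characteristic polynomial and the determinant of $A$;
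 \item computing the rank of $A$;
 \item deciding whether $Aw=b$ has a solution $w$, and printing one if it does.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $A_i$ be the leading $i\times i$ submatrix of $A$, and let $\chi_i(x)=\det(I-xA_i)$, with $\chi_0=1$. By Cramer's rule, entry $(i,i)$ of $(I-xA_i)^{-1}$ is $\chi_{i-1}/\chi_i$. The product of these ratios telescopes, so the polynomial
\[
 \pi(x)=\prod_{i=1}^n\Bigl(1+\sum_{t=1}^n A_i^t(i,i)\,x^t\Bigr)
\]
is congruent to $1/\chi_n$ modulo $x^{n+1}$. Since $\pi(0)=1$, the polynomial $H(x)=\sum_{j=0}^n(1-\pi(x))^j$ is congruent to $\chi_n$ modulo $x^{n+1}$. Its degree is at most $n^3$.

Take an admissible extension of $F$ with at least $n^3+2$ elements. We can evaluate $H$ at any point of this field with a constant number of accumulators. Each entry $A_i^t(i,i)$ is obtained from Theorem~\ref{thm:bits} when it is needed, with $A_i$ padded by zeros to order $n$. Observation~\ref{obs:coef} then gives the coefficients of $\chi_n$ one at a time. They are the coefficients of the characteristic polynomial in reverse order, and $\det A$ is $(-1)^n$ times the coefficient of $x^n$.

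(2) Apply Proposition~\ref{prop:rank} to $B=\bigl(\begin{smallmatrix}0&A\\A^{\mathsf T}&0\end{smallmatrix}\bigr)$, whose rank is $2\rank A$. Every coefficient of $\det(I-xYB)$ is a polynomial in $y$ of degree less than $4n^2$. It is nonzero exactly when it is nonzero at some point of a fixed admissible extension with at least $4n^2$ elements. We try all points and use (1). Rectangular matrices are handled by padding with zeros.

(3) The system is solvable exactly when appending $b$ to $A$ does not increase the rank. Suppose it is, and let $a_1,\dots,a_n$ be the columns of $A$. Let $J$ be the set of indices $j$ for which $a_j$ is not in the span of $a_1,\dots,a_{j-1}$. We do not store $J$; membership in it is decided by (2).

The columns indexed by $J$ form a basis of the column space, so there is a unique solution $w$ supported on $J$. For $j\in J$, its coordinate $w_j$ is the unique $\gamma\in F$ such that $b-\gamma a_j$ lies in the span of $\{a_i:i\in J\setminus\{j\}\}$. We try every $\gamma$ and test this condition by (2). The rank algorithm is nested only two deep.
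\end{proof}

\begin{corollary}
Over $\F_2$, determinants, ranks, and solutions of linear systems can be computed deterministically in polynomial time with $O(n\log\log n/\log n)$ bits.
\end{corollary}

\section{An algorithm for maximum matching}

Let $\nu(G)$ be the size of a maximum matching in a graph $G$. Lov\'asz's algorithm~\cite{Lovasz} tests for a perfect matching by assigning a random field element to each edge and computing a determinant. We cannot store that many random elements, and our determinant algorithm reads each of them many times. We generate them from a short seed by means of the following form of the isolation theorem of Svensson and Tarnawski.

For a graph with $N$ vertices and edges $e_1,e_2,\dots$, and an integer $q\ge2$, let $w_q(e_j)=(4N^2+1)^j\bmod q$. For a matching $M$, let $w_q(M)=\sum_{e\in M}w_q(e)$.

\begin{proposition}[\cite{ST}]\label{prop:ST}
There is an integer constant $c$ with the following property. If a graph with $N\ge2$ vertices has a perfect matching, then there are $\tau\le c\log^2N$ integers $q_1,\dots,q_\tau\in[2,N^c]$ such that exactly one perfect matching $M$ minimizes $(w_{q_1}(M),\dots,w_{q_\tau}(M))$ lexicographically.
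\end{proposition}

Now we can state the application.

\begin{theorem}\label{thm:matching}
There is a randomized algorithm that, given an $n$-vertex graph $G$, always outputs $\nu(G)$, runs in expected polynomial time, and uses $O(n\log\log n/\log n)$ bits. This includes the space for all random bits that it reads more than once.
\end{theorem}
\begin{proof}
Put $Q=(2n)^c$ and $\tau=\lceil c\log^2(2n)\rceil$. Let $K$ be the smallest field of characteristic $2$ with at least $16n^3\tau Q$ elements, and fix distinct elements $\beta_2,\dots,\beta_Q$ of $K$. Let $L_q$ be the polynomial of degree at most $Q-2$ that is $1$ at $\beta_q$ and $0$ at the other chosen elements.

\emph{(Testing for a perfect matching.)}
Consider a graph $G'$ with at most $2n$ vertices, and number its edges in lexicographic order. We merge the weight functions of Proposition~\ref{prop:ST} by Lagrange interpolation, a standard device in identity testing. With variables $u_1,\dots,u_\tau,z_1,\dots,z_\tau$, define for each edge $e$
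\[
 \theta_e=\prod_{i=1}^{\tau}\ \sum_{q=2}^{Q}L_q(u_i)\,z_i^{w_q(e)} .
\]
Let $T$ be the symmetric matrix that has entry $\theta_e$ at the two positions of each edge $e$ and is zero elsewhere. In characteristic $2$, the terms of $\det T$ belonging to a permutation and to its inverse cancel unless the permutation is an involution. Since the diagonal is zero,
\[
 \det T=\sum_M\prod_{e\in M}\theta_e^2,
\]
where $M$ ranges over the perfect matchings of $G'$. If there are none, then $\det T=0$.

Otherwise, take the integers $q_i$ of Proposition~\ref{prop:ST}, extend them arbitrarily to a list of length $\tau$, and substitute $u_i=\beta_{q_i}$. The term of $M$ becomes $\prod_iz_i^{2w_{q_i}(M)}$. The monomial of the isolated matching occurs exactly once, so $\det T$ is a nonzero polynomial. Its total degree is at most $4n\tau Q$. By the Schwartz--Zippel lemma~\cite{Schwartz}, it vanishes at a uniformly random point of $K^{2\tau}$ with probability at most $1/(4n^2)$.

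We draw such a point and store it in $O(\log^3n)$ bits. Any entry of $T$ at this point can be computed with $O(\log n)$ further bits. After padding $T$ with an identity block to order $2n$, Theorem~\ref{thm:det} computes its determinant within the required bounds. A nonzero value proves that $G'$ has a perfect matching.

\emph{(Estimating $\nu$.)}
A graph $H$ with $N\le n$ vertices has a matching of size $j\le N/2$ exactly when it acquires a perfect matching on adding $N-2j$ new vertices, each adjacent to all the old vertices and to no new one. Let $\tilde\nu(H)$ be the largest $j\ge1$ for which the test above succeeds, or $0$ if there is none. Always $\tilde\nu(H)\le\nu(H)$.

We use one stored point for $G$ and for all the graphs $G-v$. This involves at most $2n^2$ distinct tests. With probability at least $1/2$, all the estimates are therefore correct.

\emph{(Certifying the estimate.)}
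Let $Z$ be the set of vertices $v$ with $\tilde\nu(G-v)=\tilde\nu(G)$. Let $U$ be the set of vertices outside $Z$ that have a neighbor in $Z$. Membership in these sets is recomputed when needed. Using Reingold's logarithmic-space connectivity algorithm~\cite{Reingold}, we count the components of $G-U$ that have an odd number of vertices. Call their number $\operatorname{odd}(G-U)$.

For every vertex set $U$, the Tutte--Berge inequality gives
\[
 \nu(G)\le\tfrac12\bigl(n+|U|-\operatorname{odd}(G-U)\bigr).
\]
If the right-hand side equals $\tilde\nu(G)$, then $\tilde\nu(G)=\nu(G)$, and we output this value. Otherwise we draw a new point and start again.

When all the estimates are correct, $Z$ is the set of vertices missed by some maximum matching. The Gallai--Edmonds theorem~\cite{LP} then says that our set $U$ attains equality. The expected number of attempts is thus at most two. Each attempt nests subroutines to constant depth, so it takes polynomial time and stays within the stated space.
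\end{proof}

\section{Concluding remarks}

Our results leave several questions. The first is the determinant over the integers. Chinese remaindering, which can be done in logarithmic space~\cite{HAB}, requires primes of $\Theta(\log n)$ bits. For such primes Theorem~\ref{thm:det} gives $O(n/\log n)$ words but not $o(n)$ bits. Lemma~\ref{lem:slice} works because reduction modulo $f$ is linear over a small field, and we know no substitute for this when the characteristic is large.

Theorem~\ref{thm:matching} computes only the size of a maximum matching, and it uses randomness. We do not know how to remove either restriction for general graphs. We also do not reach space $n^{1-\varepsilon}$, which is the bound asked for in~\cite{AM}. Our formula has depth linear in the number of layers, so it has polynomial size only for $O(\log n)$ layers.

The factor $\log\log n$, on the other hand, can be reduced at the cost of a larger exponent in the running time. Lemma~\ref{lem:descent} turns an explicit formula into explicit formulas, so it can be applied again to its own output. For fixed $p$, each application replaces a field of degree $r$ over $\F_p$ with one of degree $O(1+\log r)$. Applying it a constant number of times gives the following bound, where $\log^{(j)}$ is the $j$-fold iterated logarithm, taken to be at least $1$.

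\begin{theorem}
Fix a prime $p$ and an integer $j\ge2$. For fields of characteristic $p$, the space bound in Theorem~\ref{thm:det} can be replaced with $O(n\log^{(j)}n/\log n)$ bits. The same replacement is valid in Theorem~\ref{thm:matching}.
\end{theorem}

\end{document}
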